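\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[textwidth=14cm,hcentering]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathrm K}
\renewcommand{\H}{\mathrm H}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
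\newcommand{\Map}{\operatorname{Map}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Shv}{\mathcal S}

\title{Vector bundles on affine schemes up to universal homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify vector bundles of any rank on any affine scheme of characteristic
$p$, up to universal homeomorphism of total spaces and finite covers of the
base. The rational top motivic Chern class, taken up to powers of $p$, is a
complete invariant, and the lower Chern classes play no role. There is no
hypothesis on the singularities or on the dimension. The proof studies the
classifying space of the group of additive automorphisms of perfect affine
space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On an affine variety of small dimension over an algebraically closed field,
Chern classes determine vector bundles. For smooth surfaces and threefolds this
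is due to Murthy--Swan \cite{MS76}, Mohan Kumar--Murthy \cite{MKM82} and, for
rank $2$ on threefolds in characteristic other than $2$, Asok--Fasel
\cite{AF14}. Fasel and Yakerson \cite{FY26} recently treated bundles of rank
equal to the dimension on normal surfaces and threefolds, using Chern classes in
the motivic cohomology of Elmanto and Morrow \cite{EM}. In every dimension, the
top Chern class decides whether a bundle on a smooth affine variety has a
nowhere vanishing section, provided that the rank equals the dimension
\cite{Mur94} or, in characteristic zero, is one less \cite{ABH}.

All of these results need the rank to be close to the dimension. Already for
rank $2$ on a fourfold, Chern classes do not determine the isomorphism class
\cite{MK85}. One can still ask what they determine when the rank is arbitrary.
We answer this question for the rational top Chern class in positive
characteristic.

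We identify a vector bundle with its total space and write $Y^{\pf}$ for the
perfection of an $\Fp$-scheme $Y$. Call two bundles $E$ and $E'$ on an affine
$\Fp$-scheme $X$ \emph{homeomorphic} if $E^{\pf}$ and $E'^{\pf}$ are isomorphic
over $X^{\pf}$. This means that there is a universal homeomorphism over $X$ from
$E$ to a Frobenius twist of $E'$. Call them \emph{isogenous} if the isomorphism
and its inverse can be given by additive expressions $\sum a_{ij}x_i^{p^j}$
with $j\in\Z$ (Definition~\ref{defn:isogeny}). Our main result is the following.

\begin{thmx}\label{thm:main}
Let $X$ be a connected affine $\Fp$-scheme and let $E$, $E'$ be vector bundles
of rank $r\geq1$ on $X$. The following are equivalent.
\begin{enumerate}
\item For some $n\in\Z$, we have $c_r(E')=p^nc_r(E)$ in
$\H^{2r,r}_{\mot}(X,\Q)$.
\item The bundles $E$ and $E'$ become homeomorphic on a finite cover of $X$.
\item The bundles $E$ and $E'$ become isogenous on a finite cover of $X$.
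\end{enumerate}
\end{thmx}

Here a finite cover is a finite locally free surjection. Such a cover is
injective on rational motivic cohomology, so it does not account for the
disappearance of $c_1,\dots,c_{r-1}$. In topology, the rational Pontryagin
classes of a vector bundle are invariant under fibrewise homeomorphisms, by
Novikov's theorem \cite{Nov65}. In characteristic $p$ only the Euler class
survives.

For sums of line bundles, the cover can be replaced by tensor powers.

\begin{thmx}\label{thm:lines}
Let $L_1,\dots,L_r,M_1,\dots,M_r$ be line bundles on an affine $\Fp$-scheme $X$
such that
\[
c_1(L_1)\cdots c_1(L_r)=c_1(M_1)\cdots c_1(M_r)
\quad\text{in }\H^{2r,r}_{\mot}(X,\Q).
\]
Then $\bigoplus L_i^{\otimes m}$ and $\bigoplus M_i^{\otimes m}$ are isogenous
for every sufficiently divisible $m$.
\end{thmx}

The starting point is Quillen's observation, made in connection with the Adams
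conjecture \cite{Qui68}, that Frobenius is a homeomorphism from $E$ to $F^*E$.
Since $F^*-1$ is rationally invertible on classes of rank zero in $\K_0$, some
multiple of any bundle is stably homeomorphic to a trivial bundle. That argument
raises the rank and destroys the top Chern class. The content of
Theorems~\ref{thm:main} and~\ref{thm:lines} is that the rank can be kept fixed,
and that no secondary obstruction appears, however large the dimension of $X$.

The proofs use the group $\mathrm{GL}_r(R^{\pf}[F^{\pm1}])$ of matrices of
Laurent polynomials in Frobenius. Let
\[
\Gamma=\{w\in\Z^r : w_1+\dots+w_r=0\}.
\]
For $w\in\Gamma$, the matrix $\mathrm{diag}(F^{w_1},\dots,F^{w_r})$ is a product
of elementary matrices, so it can be connected to the identity. On the other
hand, conjugation by this matrix multiplies the $i$-th Chern root by $p^{w_i}$.
The only monomials in the Chern roots fixed by all these operations are the
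powers of their product. The technical heart of the paper upgrades this remark
on characteristic classes to a statement on classifying spaces. Put
$V=\Gm\otimes\Q$, and let $w\in\Gamma$ act on the $i$-th factor of $V^r$ by
$p^{w_i}$.

\begin{thmx}\label{thm:factor}
Let $r\geq2$ and let $\mathbf H$ be an $\A^1$-invariant group object in Zariski
sheaves of spaces on smooth affine $\Fp$-schemes. Let
$\rho\colon V^r\rtimes\Gamma\to\mathbf H$ be a homomorphism sending $\Gamma$ to
the identity component of $\mathbf H(\Fp)$. Then the induced map
$(BV)^r\to B\mathbf H$ factors, up to homotopy, through the product of the first
Chern classes
\[
e\colon (BV)^r\longrightarrow K(\Q(r),2r).
\]
\end{thmx}

The main external input is the theorem of Asok, Fasel and Hopkins \cite{AFH22}
that $\A^r\smallsetminus0$ is rationally an Eilenberg--Mac Lane space. The
descent along $e$ is modelled on Zabrodsky's lemma in topology
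\cite[\S9]{Mil84}. To pass from homotopies to isogenies we use Quillen's
patching argument \cite{Qui76}, in the framework of Asok, Hoyois and Wendt
\cite{AHW17,AHW18}.

An isogeny carries sections to sections and preserves their zero sets. This
gives a version of Murthy's splitting theorem in every rank, and more generally
a way of changing the equations of a closed set. The use of Frobenius for
set-theoretic equations is familiar from the work of Cowsik and Nori
\cite{CN78}.

\begin{corx}\label{cor:zeros}
Let $X$ be an affine $\Fp$-scheme.
\begin{enumerate}
\item Let $E$, $E'$ be bundles of rank $r$ with $c_r(E)=c_r(E')$ in
$\H^{2r,r}_{\mot}(X,\Q)$. The zero set of any section of $E$ becomes, on a
finite cover, the zero set of a section of $E'$. In particular, a bundle
acquires a nowhere vanishing section on a finite cover if and only if its top
Chern class is torsion.
\item Let $s_1,\dots,s_r$ be sections of line bundles $L_1,\dots,L_r$ such that
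$c_1(L_1)\cdots c_1(L_r)$ is torsion. Then the common zero set of the $s_i$ is
the zero set of $r$ functions on $X$.
\end{enumerate}
\end{corx}

These results have definite limits. The covers and the tensor powers cannot be
omitted, and the theorems have no direct analogue in characteristic zero
(Remarks~\ref{rmk:necessary} and~\ref{rmk:charzero}). We do not determine the
torsion invariants which the covers remove. Nor do we classify bundles up to
isomorphism, so the question on rank $2$ bundles raised in \cite{FY26} is not
addressed here.

\subsection*{Structure of the paper}
Section~\ref{sec:recollection} collects the results that we use.
Section~\ref{sec:isogenies} introduces isogenies, proves that the top Chern
class is a homeomorphism invariant, and establishes patching.
Theorem~\ref{thm:factor} is proved in Section~\ref{sec:product} and
Theorem~\ref{thm:lines} in Section~\ref{sec:lines}.
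Section~\ref{sec:general} contains the proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:zeros}.

\subsection*{Notation and conventions}
All schemes are over $\Fp$, and smooth means smooth over $\Fp$. We write $F$ for
the absolute Frobenius and $R^{\pf}=\colim_F R$. Vector bundles have constant
rank. A statement holds for \emph{sufficiently divisible} $m$ if it holds for
all positive multiples of some positive integer. Limits, colimits and fibres of
spaces are meant in the homotopical sense unless we say otherwise.

\section{Recollection on motivic cohomology and motivic spheres}
\label{sec:recollection}

We abbreviate $\H^{i,j}(X)=\H^{i,j}_{\mot}(X,\Q)=\H^{i,j}_{\mot}(X,\Z)\otimes\Q$
for a quasi-compact quasi-separated scheme $X$. The first two items below are
contained in \cite[Theorem 1.1]{EM}.
\begin{enumerate}
\item (basic properties) Motivic cohomology commutes with filtered colimits of
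rings, satisfies Zariski descent and the projective bundle formula, and agrees
with Voevodsky's theory on smooth schemes. We have
$\H^{2,1}(X)=\mathrm{Pic}(X)\otimes\Q$, and $\H^{0,0}(X)=\Q$ if $X$ is connected
and noetherian.
\item ($K$-theory) The group $\H^{i,j}(X)$ is naturally isomorphic to the Adams
eigenspace of weight $j$ in $\K_{2j-i}(X)\otimes\Q$.
\item (invariance) The groups $\H^{i,j}$ are $\A^1$-invariant and invariant
under perfection. This follows from (2), because $\K[1/p]$ has both properties
\cite{Wei89}, \cite[\S2.1]{EK20}.
\item (Thom classes) Let $E$ be a bundle of rank $r$ on a connected noetherian
scheme $X$. By (1) and (3), the group $\H^{2r,r}_X(E)$ with support in the zero
section has dimension one. It is spanned by the Thom class $t_E$, which is
compatible with base change and restricts to $c_r(E)$ along the zero section.
\end{enumerate}

\begin{lm}\label{lm:injective}
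A finite cover $\pi\colon X'\to X$ of an affine scheme induces an injection on
$\H^{2r,r}$.
\end{lm}

\begin{proof}
On $\K_0(X)\otimes\Q$, the map $\pi_*\pi^*$ is multiplication by
$[\pi_*\OO_{X'}]$. This class is a unit, since its rank is everywhere positive
and classes of rank zero are nilpotent. Now use (2).
\end{proof}

Let $\Shv$ be the $\infty$-topos of Zariski sheaves of spaces on smooth affine
schemes. These schemes are noetherian of finite dimension, so equivalences in
$\Shv$ can be tested on stalks. A map in $\Shv$ is an \emph{$\A^1$-equivalence}
if it induces an equivalence on mapping spaces into every $\A^1$-invariant
object of $\Shv$. A \emph{motivic space} is an $\A^1$-invariant object which
also satisfies Nisnevich descent. We work with the Zariski topology because
patching for isogenies will only be proved for that topology.

For a presheaf of sets $P$, let $\Sing P$ be the presheaf of spaces
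$U\mapsto|P(U\times\Delta^\bullet)|$. It is $\A^1$-invariant, and the map
$P\to\Sing P$ becomes an $\A^1$-equivalence after sheafification. We need two
results of Asok, Hoyois and Wendt.

\begin{thm}[{\cite[Theorem 3.3.4]{AHW17}, \cite[\S4.2]{AHW18}}]\label{thm:AHW}
\leavevmode
\begin{enumerate}
\item A presheaf of spaces on affine schemes satisfies Zariski descent if its
value on the empty scheme is contractible and if, whenever $a,b$ generate the
unit ideal of a ring $S$, it sends the square formed by $S,S_a,S_b,S_{ab}$ to a
cartesian square.
\item The presheaf $\Sing(\A^r\smallsetminus0)$ on smooth affine schemes is a
motivic space.
\end{enumerate}
\end{thm}

Write $\widetilde C(Z)$ for the reduced $\A^1$-chain complex of a pointed space
$Z$, in Morel's $\A^1$-derived category of Nisnevich sheaves. We use the
following facts from \cite[Chapters 3, 5 and 6]{Mor12}, which hold over finite
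fields thanks to \cite{HK20}.
\begin{itemize}
\item Motivic localization preserves connectivity.
\item The higher homotopy sheaves of a motivic space are strictly
$\A^1$-invariant, and so is $\pi_1$ when it is abelian.
\item The $n$-th power map of $\Gm$ acts on $\widetilde C(\Gm)$ by
$n_\epsilon=\sum_{i=0}^{n-1}\langle(-1)^i\rangle\in\mathrm{GW}(\Fp)$.
\end{itemize}
Since $-1$ is a sum of two squares in $\Fp$, we have $n_\epsilon=n$ when $4$
divides $n$.

\begin{thm}[{Asok--Fasel--Hopkins \cite[Introduction and \S5]{AFH22}}]
\label{thm:AFH}
Over a field which is not formally real, and for $r\geq2$, the fundamental class
$\A^r\smallsetminus0\to K(\Z(r),2r-1)$ is a rational $\A^1$-weak equivalence:
it induces an isomorphism on $\widetilde C(-)\otimes\Q$.
\end{thm}

\section{Isogenies of vector bundles}\label{sec:isogenies}

For a ring $R$, let $\Lambda(R)=R^{\pf}[F^{\pm1}]$ be the skew Laurent
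polynomial ring with $Fa=a^pF$. Every perfect $R$-algebra is a left
$\Lambda(R)$-module, on which $F$ acts by Frobenius.

\begin{defn}\label{defn:isogeny}
Let $E$, $E'$ be vector bundles on $X=\Spec R$, viewed as projective modules. An
\emph{isogeny} from $E$ to $E'$ is an isomorphism of right $\Lambda(R)$-modules
\[
E\otimes_R\Lambda(R)\longrightarrow E'\otimes_R\Lambda(R).
\]
For an $R$-algebra $S$, we write $I(E,E')(S)$ for the set of isogenies from
$E_S$ to $E'_S$.
\end{defn}

An isogeny induces an additive bijection $E\otimes_RB\to E'\otimes_RB$,
naturally in the perfect $R$-algebra $B$. Hence it induces an isomorphism
$E^{\pf}\simeq E'^{\pf}$ over $X^{\pf}$. Isogenies over $X$ and over $X^{\pf}$
are the same thing.

If $E$ and $E'$ are the images of idempotent matrices $\varepsilon$ and
$\varepsilon'$, an isogeny is a pair of matrices $(u,v)$ over $\Lambda(R)$ with
\begin{equation}\label{eq:isogeny}
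u=\varepsilon'u\varepsilon,\qquad v=\varepsilon v\varepsilon',\qquad
vu=\varepsilon,\qquad uv=\varepsilon'.
\end{equation}
In particular $I(E,E')$ is a Zariski sheaf on affine $X$-schemes. The pair
$(F\varepsilon,\varepsilon F^{-1})$ is an isogeny from $E$ to $F^*E$, so a line
bundle $L$ is isogenous to $L^{\otimes p}$.

\begin{prop}\label{prop:invariance}
Let $E$, $E'$ be homeomorphic bundles of rank $r$ on a connected affine scheme
$X$. Then $c_r(E')=p^nc_r(E)$ in $\H^{2r,r}(X)$ for some $n\in\Z$.
\end{prop}

\begin{proof}
Let $\tau\colon E^{\pf}\to E'^{\pf}$ be an isomorphism over $X^{\pf}$. The
bundles, $\tau$ and $\tau^{-1}$ descend to a finitely generated subring, so we
may assume that $X$ is of finite type. After composing with a translation, $\tau$
preserves the zero sections. By properties (3) and (4) above, we have
$\tau^*t_{E'}=\lambda t_E$ for some $\lambda\in\Q$. Restricting to the zero
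section gives $c_r(E')=\lambda c_r(E)$.

We compute $\lambda$ in the fibre over a closed point, with finite residue field
$\kappa$. There $\tau$ is an automorphism of $(\A^r_\kappa)^{\pf}$ fixing the
origin. For large $a$, the $p^a$-th powers of its components define a morphism
$g\colon\A^r_\kappa\to\A^r_\kappa$, and $g^*[0]=p^{ar}\lambda[0]$ in cohomology
with support at the origin. The morphism $g$ is a universal homeomorphism, hence
finite flat of degree a power of $p$, and the origin is the only point of
$g^{-1}(0)$. So $g^*[0]=\deg(g)[0]$ and $\lambda\in p^{\Z}$.
\end{proof}

We next check that Quillen's argument \cite{Qui76} applies to isogenies. Write
$\mathcal A=I(E,E)$, a sheaf of groups.

\begin{lm}\label{lm:dilation}
Let $S$ be an $R$-algebra and $a\in S$. Let $\theta(z)\in\mathcal A(S_a[z])$
satisfy $\theta(0)=1$. Then $\theta(a^Nz)$ lifts to $\mathcal A(S[z])$ for all
large $N$.
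\end{lm}

\begin{proof}
Write $\theta=(\varepsilon+\alpha,\varepsilon+\beta)$ as in \eqref{eq:isogeny}.
The entries of $\alpha$ and $\beta$ are finite sums of terms $sz^\nu F^j$, with
$s\in(S^{\pf})_a$ and $0<\nu\in\Z[1/p]$. The substitution $z\mapsto a^Nz$
multiplies such a term by $a^{N\nu}$. So, after a substitution of this kind,
$\alpha$ and $\beta$ lift to matrices over $\Lambda(S[z])$ which vanish at
$z=0$. The lifts satisfy the finitely many equations \eqref{eq:isogeny} at
$z=0$, and also after inverting $a$. The error terms are therefore killed by a
second such substitution.
\end{proof}

\begin{prop}\label{prop:patching}
The presheaf $\Sing I(E,E')$ on affine $X$-schemes satisfies the hypotheses of
Theorem~\ref{thm:AHW}(1). The simplicial sets
$I(E,E')(S[\Delta^\bullet])$ are Kan complexes.
\end{prop}

\begin{proof}
Write $I=I(E,E')$. The simplicial set $I(S[\Delta^\bullet])$ is either empty or
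isomorphic to the simplicial group $\mathcal A(S[\Delta^\bullet])$, so it is a
Kan complex. It is a point if $S=0$.

Let $a,b$ generate the unit ideal of $S$. If $I(S_a)$ or $I(S_b)$ is empty, the
square is trivially cartesian. Otherwise choose elements $u_a$, $u_b$ of these
sets, and consider
\[
\mu\colon I(S_a[\Delta^\bullet])\times I(S_b[\Delta^\bullet])\longrightarrow
\mathcal A(S_{ab}[\Delta^\bullet]),\qquad (u,v)\longmapsto u^{-1}v.
\]
The strict fibre of $\mu$ over $1$ is $I(S[\Delta^\bullet])$, and its homotopy
fibre over $1$ is the homotopy pullback of our square. It is therefore enough to
show that $\mu$ is a Kan fibration.

Writing $u=u_ax$ and $v=u_by$ identifies $\mu$ with the orbit map
$(x,y)\mapsto x^{-1}(u_a^{-1}u_b)y$ for an action of the simplicial group
$\mathcal A(S_a[\Delta^\bullet])\times\mathcal A(S_b[\Delta^\bullet])$. Hence
$\mu$ is a Kan fibration onto its image. It remains to show that this image is a
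union of connected components.

Let $\sigma(t)\in\mathcal A(S_{ab}[t_1,\dots,t_q])$ be a simplex with a vertex
in the image, and choose coordinates so that this vertex is $t=0$. Apply
Lemma~\ref{lm:dilation} to
\[
\sigma((w+z)t)\,\sigma(wt)^{-1}\in\mathcal A\bigl((S_a[t,w])_b[z]\bigr)
\quad\text{and}\quad
\sigma(0)^{-1}\sigma(zt)\in\mathcal A\bigl((S_b[t])_a[z]\bigr),
\]
and let $N$ work for both. Choose $c\in a^NS$ with $1-c\in b^NS$. In the product
\[
\sigma(t)=\bigl(\sigma(t)\sigma(ct)^{-1}\bigr)\cdot\sigma(0)\cdot
\bigl(\sigma(0)^{-1}\sigma(ct)\bigr),
\]
the first factor lifts to $S_a[t]$ and the last one to $S_b[t]$. So $\sigma$
lies in the image of $\mu$.
\end{proof}

\section{The product of the first Chern classes}\label{sec:product}

In this section $r\geq2$ and we work in $\Shv$. Put $K=K(\Q(r),2r)$, so that
$\pi_0K(U)=\H^{2r,r}(U)$. The complex $\Q(r)$ has no cohomology sheaves in
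degrees above $r$. Hence $K$ and $\Omega K$ are connected objects of $\Shv$.

We represent $BV$ by the sheaf of simplicial $\Q$-vector spaces corresponding to
$V[1]\simeq\Q(1)[2]$. The map $e$ of Theorem~\ref{thm:factor} is the composite
\[
(BV)^r\longrightarrow(BV)^{\otimes r}\longrightarrow K
\]
of the universal multilinear map with the product in motivic cohomology. Let
$W\subset(BV)^r$ be the fat wedge, that is, the subsheaf where at least one
coordinate is the base point. The first map above is strictly $\Gamma$-invariant,
since $\prod p^{w_i}=1$ for $w\in\Gamma$, and it is zero on $W$.

Put $N=V^r\rtimes\Gamma$, so that $BN$ is the homotopy orbit space
$((BV)^r)_{h\Gamma}$. We have just seen that $e$ extends to a map
$\bar e\colon BN\to K$ with a preferred null-homotopy on $W_{h\Gamma}$. If $\Psi$
denotes the fibre of $\bar e$, we obtain a map
\begin{equation}\label{eq:comparison}
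W_{h\Gamma}\longrightarrow\Psi\qquad\text{over }BN.
\end{equation}
The inclusion $W\to(BV)^r$ is the pushout-product of $r$ copies of $*\to BV$, so
its fibre is the $r$-fold join $V^{*r}$. Pulling back \eqref{eq:comparison} to
the base point of $BN$ thus gives a map
\[
j\colon V^{*r}\longrightarrow\Omega K.
\]

\begin{prop}\label{prop:join}
The map $j$ is an $\A^1$-equivalence in $\Shv$.
\end{prop}

\begin{proof}
We have $V^{*r}=\colim\Gm^{*r}$, where the colimit is taken along the power
maps. In $\Shv$, the inclusion $\A^r\smallsetminus0\to\A^r$ is the
pushout-product of $r$ copies of $\Gm\to\A^1$. Contracting $\A^1$ gives an
$\A^1$-equivalence $\A^r\smallsetminus0\to\Gm^{*r}$, under which the $n$-th
power map corresponds to $\phi_n(x)=(x_1^n,\dots,x_r^n)$. Put
\[
Q=\Sing(\A^r\smallsetminus0),\qquad Q_\infty=\colim_{\phi_n}Q.
\]
By Theorem~\ref{thm:AHW}(2), $Q$ is a motivic space, and hence so is the
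filtered colimit $Q_\infty$. Thus $Q_\infty$ is the $\A^1$-localization of
$V^{*r}$ in $\Shv$. We must show that the induced map $Q_\infty\to\Omega K$ is
an equivalence. Both sides are motivic spaces, so for the rest of the proof we
may use the Nisnevich topology.

The adjoint of $j$ is the composite
\[
\Sigma V^{*r}\simeq(\Sigma V)^{\wedge r}\longrightarrow
(BV)^{\wedge r}=(BV)^r/W\longrightarrow K.
\]
Its restriction to $(\Sigma\Gm)^{\wedge r}$ is the external product of $r$
copies of the generator of the reduced group
$\widetilde{\H}^{2,1}_{\mot}(\Sigma\Gm,\Z)$. So $Q\to\Omega K$ is the
fundamental class, up to sign.

On stalks, $\Omega K$ is the rationalization of the connected simplicial abelian
group $K(\Z(r),2r-1)$. Therefore Theorem~\ref{thm:AFH} identifies
$\widetilde C(\Omega K)$ with $\widetilde C(Q)\otimes\Q$. When $4$ divides $n$,
the map $\phi_n$ acts on $\widetilde C(Q)$ by $n^r$, so
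$\widetilde C(Q_\infty)$ is also $\widetilde C(Q)\otimes\Q$. It follows that
$Q_\infty\to\Omega K$ induces an isomorphism on $\widetilde C$, and hence on
cohomology with coefficients in any strictly $\A^1$-invariant sheaf.

Call a connected motivic space \emph{simple} if $\pi_1$ acts trivially on all
its homotopy sheaves. The Postnikov tower of such a space $Z$ converges and
consists of principal fibrations with strictly $\A^1$-invariant coefficients. So
$\Map(\Omega K,Z)\to\Map(Q_\infty,Z)$ is an equivalence for every simple $Z$.

The loop space $\Omega K$ is simple. The space $Q$ is the motivic localization
of an $(r-1)$-fold suspension, so it is connected, and simply connected if
$r\geq3$. If $r=2$, it is equivalent to the motivic localization of the group
$\mathrm{SL}_2$. Hence $Q$ is simple in all cases, and so is the filtered
colimit $Q_\infty$. We conclude by the Yoneda lemma.
\end{proof}

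The base point of $W$ is fixed by $\Gamma$, and gives a section $s$ of the
projection $\pi\colon W_{h\Gamma}\to B\Gamma$. Let $B^+$ be the simply connected
space obtained from $B\Gamma$ by attaching discs along a basis of $\Gamma$.

\begin{lm}\label{lm:wedge}
The map $B^+\to B^+\sqcup_{B\Gamma}W_{h\Gamma}$ is an equivalence in $\Shv$.
\end{lm}

\begin{proof}
We pass to stalks, so that $V$ is a $\Q$-vector space. The reduced integral
homology of $W$ is the sum of the $\Q$-vector spaces
\[
\textstyle\bigwedge^{a_1}V\otimes\dots\otimes\bigwedge^{a_r}V,
\]
taken over the tuples $(a_i)$ with at least one zero entry and at least one
nonzero entry. An element $w\in\Gamma$ acts on such a summand by the scalar
$p^{\sum a_iw_i}$. The $a_i$ are not all equal, so this scalar differs from $1$
for some $w$. As $\Gamma$ is abelian, its homology with coefficients in the
summand vanishes. Thus $s$ is an isomorphism on integral homology, and so is the
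map in the statement.

The group $\pi_1(W_{h\Gamma})=\pi_1(W)\rtimes\Gamma$ is generated by $\Gamma$
and by the $r$ copies of $V$. Killing $\Gamma$ imposes the relation $v^p=v$ on
each copy. Since $V$ is divisible by $p-1$, the pushout is simply connected.
Whitehead's theorem now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Put $Y=B\mathbf H$ and $f=B\rho\colon BN\to Y$, and write $\pi$ for all
projections to $B\Gamma$. We show that $f$ factors through
\[
(\bar e,\pi)\colon BN\longrightarrow K\times B\Gamma.
\]
The theorem follows by restricting to $(BV)^r$.

To an object $Z\to K$ of $\Shv_{/K}$, associate the space of pairs consisting of
a map $\psi\colon Z\times B\Gamma\to Y$ and a homotopy between the pullbacks of
$\psi$ and $f$ to $Z\times_KBN$. This functor sends colimits to limits, so it is
represented by an object $\mathcal D\to K$. We need a section of
$\mathcal D\to K$, and we will show that this map is an equivalence. As $K$ is
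connected, this can be checked over the base point.

So fix a smooth affine scheme $U$. For an object $T$ over $BN$, let $D(T)$ be
the space of pairs consisting of a map $\psi\colon U\times B\Gamma\to Y$ and a
homotopy $\psi\pi\simeq f$ on $U\times T$. We have to prove that $D(\Psi)$ is
contractible.

We first show that $D(\Psi)\to D(W_{h\Gamma})$ is an equivalence. It is enough
to compare the fibres over a fixed $\psi$. Let $\mathcal J\to U\times BN$ be the
sheaf of homotopies from $\psi\pi$ to $f$. The two fibres are the global
sections of the internal mapping objects
\[
\underline{\Map}(U\times\Psi,\mathcal J)\quad\text{and}\quad
\underline{\Map}(U\times W_{h\Gamma},\mathcal J)
\]
in $\Shv_{/U\times BN}$. We may compare these objects after pulling back along
the effective epimorphism $U\to U\times BN$, and locally on $U$. Then
$\mathcal J$ becomes $U\times\mathbf H$, because $Y$ is connected, and
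\eqref{eq:comparison} becomes $j$. So we need the map
\[
\Map(U'\times\Omega K,\mathbf H)\longrightarrow\Map(U'\times V^{*r},\mathbf H)
\]
to be an equivalence for every smooth affine $U'$. This follows from
Proposition~\ref{prop:join}, since $\mathbf H(U'\times-)$ is an $\A^1$-invariant
sheaf.

We now show that $D(W_{h\Gamma})$ is contractible. Consider the maps
\[
\Map(U\times B\Gamma,Y)\xrightarrow{\ \pi^*\ }\Map(U\times W_{h\Gamma},Y)
\xrightarrow{\ s^*\ }\Map(U\times B\Gamma,Y),
\]
whose composite is the identity. By the hypothesis on $\rho(\Gamma)$, the map
$fs$ extends to $B^+$. Choose an extension. The fibre of $s^*$ over $fs$ is then
the space of further extensions from $U\times B^+$ to
$U\times(B^+\sqcup_{B\Gamma}W_{h\Gamma})$, which is contractible by
Lemma~\ref{lm:wedge}. Hence $s^*$ is an equivalence over the connected component
of $fs$, and $\pi^*$ is its inverse there. In particular, the fibre of $\pi^*$
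over $f$ is contractible. This fibre is $D(W_{h\Gamma})$.
\end{proof}

\section{Sums of line bundles}\label{sec:lines}

Let $G(R)=\mathrm{GL}_r(\Lambda(R))$ be the group of isogenies of the trivial
bundle. It receives a homomorphism from $\Gm^r$, whereas
Theorem~\ref{thm:factor} requires one from $V^r$. To remedy this, we consider
all sufficiently divisible tensor powers at once. For a sequence
$(P_m)_{m\geq1}$ of presheaves of sets, put
\[
P^*=\colim_n\ \prod_{n\mid m}P_m,
\]
where the positive integers $n$ are ordered by divisibility. The set $P^*(X)$ is
nonempty if and only if $P_m(X)$ is nonempty for all sufficiently divisible $m$.

\begin{lm}\label{lm:star}
Let $E_m$, $E'_m$ be bundles on an affine scheme $X$, and put
$I_m=I(E_m,E'_m)$. Then $I^*$ and $\Sing I^*$ are Zariski sheaves on affine
$X$-schemes.
\end{lm}

\begin{proof}
The construction $(P_m)\mapsto P^*$ commutes with finite limits, which gives the
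claim for $I^*$. Products and filtered colimits of Kan complexes preserve
homotopy cartesian squares. So the claim for $\Sing I^*$ follows from
Proposition~\ref{prop:patching} and Theorem~\ref{thm:AHW}(1).
\end{proof}

\begin{prop}\label{prop:smooth}
Theorem~\ref{thm:lines} holds when $X$ is smooth.
\end{prop}

\begin{proof}
If $r=1$, then $L_1\otimes M_1^{-1}$ is torsion and the claim is clear. Let
$r\geq2$. Form $G^*$ from the constant sequence $G$, and put
$\mathbf H=\Sing G^*$. By Lemma~\ref{lm:star}, this is an $\A^1$-invariant group
object of $\Shv$. Define
\[
\rho\colon V^r\rtimes\Gamma\longrightarrow G^*,\qquad
\bigl(u_1^{1/n},\dots,u_r^{1/n};w\bigr)\longmapsto
\Bigl(\mathrm{diag}\bigl(u_1^{m/n}F^{w_1},\dots,u_r^{m/n}F^{w_r}\bigr)
\Bigr)_{n\mid m}.
\]
This is well defined, and it is a homomorphism because $FuF^{-1}=u^p$. By
Whitehead's lemma, $\mathrm{diag}(F^{w_1},\dots,F^{w_r})$ is a product of
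elementary matrices over $\Fp[F^{\pm1}]$ for $w\in\Gamma$. So $\rho(\Gamma)$
lies in the identity component of $\mathbf H(\Fp)$, and
Theorem~\ref{thm:factor} applies.

The families $(L_i)$ and $(M_i)$ define two maps $X\to(BV)^r$. By hypothesis
their composites with $e$ are homotopic. Hence their composites with
$(BV)^r\to B\mathbf H$ are homotopic. In other words, the sheaf $\mathcal I$ of
homotopies between these two maps $X\to B\mathbf H$ has a global section.

We identify $\mathcal I$. Choose a finite affine open cover of $X$ trivializing
all the line bundles, and let $g_{\alpha\beta}$ and $h_{\alpha\beta}$ be the
resulting diagonal cocycles for $\bigoplus L_i$ and $\bigoplus M_i$. Then
$\mathcal I$ is the twist of $\mathbf H$ by the $G^*$-valued cocycles
$(g_{\alpha\beta}^m)_m$ and $(h_{\alpha\beta}^m)_m$, acting on the right and on
the left. The twist of the sheaf $G^*(-\times\Delta^q)$ by the same cocycles is
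$I^*(-\times\Delta^q)$, where
\[
I_m=I\Bigl(\bigoplus L_i^{\otimes m},\bigoplus M_i^{\otimes m}\Bigr).
\]
Twisting commutes with geometric realization, so $\mathcal I$ is the sheaf
associated with $\Sing I^*$. By Lemma~\ref{lm:star}, it is $\Sing I^*$ itself.
Therefore $I^*(X)$ is nonempty, as required.
\end{proof}

We pass to singular schemes by pulling back from a smooth universal example, in
the spirit of \cite[Appendix A]{EHKSY}. Let $J_d$ be the smooth affine scheme of
idempotent matrices of rank one and size $d+1$. On an affine scheme, any line
bundle generated by $d+1$ sections is a pullback of the tautological line bundle
of $J_d$. The product $T=J_d^{2r}$ carries tautological line bundles
$\mathcal L_i$, $\mathcal M_i$ and the class
\[
\delta=\prod c_1(\mathcal L_i)-\prod c_1(\mathcal M_i)
\in\H^{2r,r}(T)\subset\K_0(T)\otimes\Q.
\]
We say that a pair $(P,P')$ of bundles on $T$ \emph{represents} $\delta$ if
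$[P]-[P']=a\delta$ in $\K_0(T)\otimes\Q$ for some integer $a\neq0$. Such pairs
exist, and $P$ and $P'$ have the same rank.

\begin{lm}\label{lm:universal}
Let $(P,P')$ represent $\delta$. There is an integer $n\geq1$ with the following
property. If $X$ is affine and $\varphi\colon X\to T$ is a morphism with
$\varphi^*P\simeq\varphi^*P'$, then $\bigoplus\varphi^*\mathcal L_i^{\otimes m}$
and $\bigoplus\varphi^*\mathcal M_i^{\otimes m}$ are isogenous for every positive
multiple $m$ of $n$.
\end{lm}

\begin{proof}
The scheme $S=\mathrm{Isom}_T(P,P')$ is smooth and affine, and $\delta$ vanishes
on it. Apply Proposition~\ref{prop:smooth} to $S$ to obtain $n$. Any $\varphi$ as
in the statement factors through $S$, and isogenies pull back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
For large $d$, the given line bundles are the pullbacks of the $\mathcal L_i$
and $\mathcal M_i$ along some $\varphi\colon X\to T$. Let $(P,P')$ represent
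$\delta$. Since $\varphi^*\delta=0$, the class $[\varphi^*P]-[\varphi^*P']$ is
torsion in $\K_0(X)$. For suitable $a\geq1$ and $b\geq0$, the bundles
$P^{\oplus a}\oplus\OO^b$ and $P'^{\oplus a}\oplus\OO^b$ therefore have
isomorphic pullbacks. They still represent $\delta$, so
Lemma~\ref{lm:universal} applies.
\end{proof}

\section{Arbitrary vector bundles}\label{sec:general}

We want to split the bundles on a finite cover and then extract roots of the
summands. For this, the exponent in Theorem~\ref{thm:lines} must be known before
the roots are chosen. In the proof above it depends on the order of a torsion
class, so we first show how to remove that class.

\begin{lm}\label{lm:torsion}
Let $X$ be affine of finite type and of dimension at most $d$. Let $P$, $P'$ be
bundles of rank greater than $d$ such that $[P]-[P']$ is torsion in $\K_0(X)$.
Then there is a finite \'etale cover $X'\to X$ such that $P$ and $P'$ are
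isomorphic on $X'^{\pf}$.
\end{lm}

\begin{proof}
The class $\alpha=[P]-[P']$ is pulled back from a product of Grassmannians over
$\Fp$. So it lies in a finitely generated subgroup of $\K_0(X)$ which is stable
under $F^*$. As $\alpha$ is torsion, its orbit under $F^*$ is finite. Choose
$a\geq0$ and $b\geq1$ such that $\beta=(F^a)^*\alpha$ is fixed by $(F^b)^*$.

Write $\beta=[A]-[\OO^n]$ with $A$ of rank $n>d$. By Bass's cancellation theorem
\cite{Bas68}, stably isomorphic bundles of rank greater than $d$ are isomorphic.
Hence there is an isomorphism $(F^b)^*A\simeq A$. The frames of $A$ compatible
with it form a finite \'etale cover $X'\to X$, by Lang's theorem (see
\cite[\S1]{LS77}), and $A$ is trivial on $X'$. Applying cancellation again, we
find that $(F^a)^*P\simeq(F^a)^*P'$ on $X'$. Since $F$ is an automorphism of
$X'^{\pf}$, the lemma follows.
\end{proof}

\begin{prop}\label{prop:uniform}
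For all $r$ and $d$ there is an integer $n=n(p,r,d)\geq1$ with the following
property. Let $X$ be affine of finite type and of dimension at most $d$, and let
$L_i$, $M_i$ be as in Theorem~\ref{thm:lines}. Then $\bigoplus L_i^{\otimes n}$
and $\bigoplus M_i^{\otimes n}$ are isogenous on a finite \'etale cover of $X$.
\end{prop}

\begin{proof}
On $T=J_d^{2r}$, fix a pair $(P,P')$ of rank greater than $d$ representing
$\delta$, and let $n$ be given by Lemma~\ref{lm:universal}. Every line bundle on
$X$ is generated by $d+1$ sections, so the $L_i$ and $M_i$ come from a map
$\varphi\colon X\to T$. The class $[\varphi^*P]-[\varphi^*P']$ is torsion. Take
$X'$ as in Lemma~\ref{lm:torsion} and apply Lemma~\ref{lm:universal} to
$X'^{\pf}\to T$. We obtain an isogeny over $X'^{\pf}$, which is the same as an
isogeny over $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Isogenous bundles are homeomorphic, so (3) implies (2).

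Assume (2). Since $X$ is connected, the cover has finitely many connected
components, and each of them is again a finite cover of $X$. Applying
Proposition~\ref{prop:invariance} to one component and then
Lemma~\ref{lm:injective}, we obtain (1).

Assume (1); connectedness will not be used in this direction. Since motivic
cohomology commutes with filtered colimits of rings, we may suppose that $X$ is
of finite type, of dimension $d$ say. By the splitting principle of Gabber, Liu
and Lorenzini \cite[\S6]{GLL15}, a vector bundle on an affine scheme becomes a
sum of line bundles on a finite cover. So we may suppose that $E=\bigoplus L_i$
and $E'=\bigoplus M_i$. Replacing $L_1$ or $M_1$ by its $p$-th power does not
change the isogeny class. We may therefore arrange that
\[
\prod c_1(L_i)=\prod c_1(M_i)\quad\text{in }\H^{2r,r}(X).
\]

Let $m=n(p,r,d)$. As in \cite{BG71}, any line bundle on $X$ acquires an $m$-th
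root on a finite cover: it is the pullback of $\OO(1)$ along a map to
$\mathbb P^d$, and we pull back the $m$-th power map of $\mathbb P^d$. Doing
this $2r$ times, we may suppose that $L_i=\widetilde L_i^{\otimes m}$ and
$M_i=\widetilde M_i^{\otimes m}$. None of these covers changes the dimension.
Dividing by $m^r$ gives
$\prod c_1(\widetilde L_i)=\prod c_1(\widetilde M_i)$. By
Proposition~\ref{prop:uniform}, applied to these roots, $E$ and $E'$ are
isogenous on a further finite cover. This is (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
For (1), pass to a finite cover $\Spec R$ carrying an isogeny $\tau$ from $E$ to
$E'$. If $s$ is a section of $E$, then $\tau(s)\in E'\otimes_RR^{\pf}$ has the
same zero set as $s$, because $\tau$ is an additive bijection on each fibre. The
section $\tau(s)$ involves finitely many roots $f_j^{1/q}$, with $f_j\in R$ and
$q$ a power of $p$. It therefore lifts to a section of $E'$ over
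$R'=R[t_j]/(t_j^q-f_j)$. The scheme $\Spec R'$ is a finite cover of $\Spec R$,
and $\Spec R^{\pf}\to\Spec R'$ is a homeomorphism. So the lift has the required
zero set.

If $c_r(E')$ is torsion, we apply this to $E=\OO^r$ and a nowhere vanishing
section. The converse follows from Lemma~\ref{lm:injective}.

For (2), write $X=\Spec R$. Theorem~\ref{thm:lines} gives an isogeny from
$\bigoplus L_i^{\otimes m}$ to $\OO^r$ for some $m$. It sends
$(s_1^m,\dots,s_r^m)$ to an $r$-tuple in $R^{\pf}$ with the same zero set.
Suitable $p$-th powers of its entries come from $R$.
\end{proof}

\begin{rmk}\label{rmk:necessary}
Let $X$ be the base change of $J_d$ to $\overline{\mathbb F}_p$, and let $L$ be
the tautological line bundle. By Theorem~\ref{thm:lines}, the bundle
$L^{\otimes m}\oplus\OO$ is homeomorphic to $\OO^2$ for sufficiently divisible
$m$, although its Chern character is nonzero in every degree up to $d$.

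Any such $m$ is divisible by every prime $\ell\neq p$ with $\ell\leq d+1$.
Indeed, a homeomorphism preserves \'etale cohomology with $\Z/\ell$-coefficients
and support in the zero section, together with the Steenrod operations. The
operation $P^1$ (or $\mathrm{Sq}^2$ if $\ell=2$) kills the Thom class of
$\OO^2$, and it multiplies that of $L^{\otimes m}\oplus\OO$ by
$(m\,c_1(L))^{\ell-1}$. Since $X$ has the cohomology of $\mathbb P^d$, this
class vanishes only if $\ell$ divides $m$. So neither the powers in
Theorem~\ref{thm:lines} nor the covers in Theorem~\ref{thm:main} can be omitted.
\end{rmk}

\begin{rmk}\label{rmk:charzero}
Over a normal variety of characteristic zero, a universal homeomorphism between
vector bundles over the base is an isomorphism of schemes. Its differential
along the zero section is then an isomorphism of bundles, so all Chern classes
are preserved.
\end{rmk}

\end{document}
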